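\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\nor}{\mathbf{n}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Ohm's law and recurrence of the Galton board\\
for periodic Lorentz gases in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a particle moving under a constant force among periodic convex
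scatterers in $\R^d$, with finite horizon. With a Gaussian thermostat and a weak
force, we construct the steady state and prove Ohm's law and the Einstein
relation. Without a thermostat (the Galton board), we prove that the particle
almost surely returns to bounded depth if $d\le3$. If $d\ge4$, it returns from
depth $y$ with probability of order $y^{-(d-3)/2}$, and otherwise accelerates
without bound. These laws were known for $d=2$. The approach is a Lasota--Yorke
inequality on wave fronts, uniform in the force, which comes from counting
itineraries with few bad steps.
\end{abstract}

\section{Introduction}

The periodic Lorentz gas is the simplest mechanical model of conduction, and in
the plane its response to a constant force is well understood. When a Gaussian
thermostat keeps the speed fixed, Chernov, Eyink, Lebowitz and Sinai~\cite{CELS}
proved that a weak force creates a steady current obeying Ohm's law; see
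also~\cite{C,DZ}. Without the thermostat the system is Galton's board. Chernov
and Dolgopyat~\cite{CD} proved that the planar board is recurrent, although the
typical speed of the particle grows.

In higher dimensions, however, a grazing collision expands strongly in only one
direction, and this no longer obviously compensates for the cutting of unstable
manifolds. At zero force, B\'alint and T\'oth~\cite{BT1} proved exponential mixing
under an assumption on the complexity of the singularities. They also showed that
complexity can grow exponentially~\cite{BT2}, and according to~\cite{Ex} no table
is known to satisfy their assumption; see the surveys~\cite{Sz,DL}. With a force,
hyperbolicity was studied by Wojtkowski~\cite{W}, but to our knowledge neither
Ohm's law nor the long-time behaviour of the Galton board has been established
for $d\ge3$. For the latter, stochastic approximations of the
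motion~\cite{RT,BR} predict a change from recurrence to transience between
dimensions three and four.

The present approach resembles a strategy of Arbieto and Matheus~\cite{AM}. They
consider maps with some bad inverse branches, bound the number of itineraries in
which such branches are frequent, and obtain a Lasota--Yorke inequality that
survives perturbation. For us a bad step is a cut which may double the variation
of a density on a wave front. We show that the grazing branch of such a cut has
one more direction of negligible variation than its parent. This can happen only
$d-1$ times along an itinerary, so a binomial sum bounds the total loss, whatever
the complexity. The outcome is our main result:

\begin{quote}
``In every dimension, a finite-horizon periodic Lorentz gas obeys Ohm's law and
the Einstein relation. Its Galton board is recurrent if and only if $d\le3$.''
\end{quote}

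Several other ingredients are classical. Bounded variation was used for
expanding maps in several variables by G\'ora and Boyarsky~\cite{GB}. Section~4
combines coupling of standard pairs, as developed by Young, Chernov and
Dolgopyat, with a stability argument in the spirit of~\cite{KL}. The derivation
of Ohm's law from the Kawasaki identity follows~\cite{CELS}, and the test
functions for the Galton board follow Lamperti~\cite{La}. Appendix~III is a form
of the Hopf argument of Sinai and Chernov~\cite{SC}, which was made rigorous for
algebraic scatterers in~\cite{BCST}.

The paper is organized as follows. Section~2 describes the tables and states the
theorems. Section~3 proves the Lasota--Yorke inequality, section~4 deduces loss
of memory under weak constant fields, and section~5 proves the theorems.
Section~6 contains comments. Three appendices hold the geometric facts and the
ergodic argument used on the way.

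We leave two questions open.
\begin{itemize}
\item Do the theorems hold when scatterers may overlap, creating corners?
\item Is the current a differentiable function of the field away from zero?
\end{itemize}

\section{Preliminaries}

\subsection{The class of tables and fields}

Let $d\ge2$ and $m=d-1$. We assume:

\medskip
(H1) The scatterers form a locally finite, $\Z^d$-periodic family of pairwise
disjoint compact convex bodies in $\R^d$. Their boundaries are $C^3$, with
positive definite second fundamental form.

\medskip
(H2) Every straight line meets the interior of some scatterer.

\medskip
Explicit examples are given in~\cite{Es,Ex}. Let $\Gamma$ be the union of the
boundaries, $\nor$ the outer normal, $K=D\nor$, and $R_q$ the reflection in the
tangent plane at $q$. We mark a \emph{centre} in each scatterer, periodically.

A \emph{field} is a vector field $F$ on $\R^d$ with $\|F\|_{C^3}\le\varepsilon_0$,
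where $\varepsilon_0$ is a small constant depending on the table. The particle
has unit speed, is reflected at $\Gamma$, and otherwise obeys
\begin{equation}\label{e.motion}
\dot q=v,\qquad \dot v=F(q)-\la F(q),v\ra v .
\end{equation}
By compactness, free paths have lengths in a fixed interval $[\tau_-,\tau_+]$
with $\tau_->0$. Let $M$ be the set of collisions $(q,v)$ modulo $\Z^d$, where
$v$ is the incoming velocity and $c=-\la v,\nor(q)\ra\ge0$. Let $\mu$ be the
probability on $M$ proportional to $c\,dq\,dv$. We write $q_j$ for the successive
collision points in $\R^d$.

A constant field $F=E$ gives the \emph{thermostatted Lorentz gas}, with collision
map $T_E$. The map $T_0$ preserves $\mu$.

The \emph{Galton board} is Newton's equation $\ddot q=\gamma$, $|\gamma|=1$, with
the same reflections. On an energy level, the kinetic energy is
$y=\la\gamma,q\ra+\mathrm{const}$; we call it the \emph{depth}. The depth of a
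scatterer is that of its centre. Parametrized by arc length, the trajectories
solve~\eqref{e.motion} with $F=\gamma/(2y)$.

\subsection{Statement of the main theorems}

\begin{maintheorem}\label{t.A}
Assume (H1) and (H2), and let $\bar\tau$ be the mean free path of $T_0$. The
diffusion matrix of $T_0$,
\[
\mathbf D=\lim_{n\to\infty}\frac1{n\bar\tau}\int(q_n-q_0)^{\otimes2}\,d\mu,
\]
exists and is positive definite. There are $\varepsilon_1,C,\kappa>0$ such that
the following holds for $|E|\le\varepsilon_1$.
\begin{enumerate}
\item There is a probability $\mu_E$ on $M$ such that, for Lipschitz $\varphi$,
\[
\Big|\int\varphi\circ T_E^n\,d\mu-\int\varphi\,d\mu_E\Big|
\le C\|\varphi\|_{\rm Lip}\,e^{-\kappa n},
\]
and the Birkhoff averages of $\varphi$ tend to $\int\varphi\,d\mu_E$ at
$\mu$-almost every point.
\item For $\mu$-almost every initial condition, $q(t)/t$ converges to a vector
$\mathbf J(E)$ independent of that condition, and
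\[
\mathbf J(E)=\frac{d-1}2\,\mathbf D E+O\big(|E|^2\log^3(1/|E|)\big).
\]
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{t.B}
Assume (H1) and (H2), and let $L$ be sufficiently large. Start the Galton board
on a scatterer of depth $y_0>L$, with the law $\mu$ conditioned on that
scatterer. Let $p$ be the probability of ever hitting a scatterer of depth at
most $L$.
\begin{enumerate}
\item If $d\le3$, then $p=1$.
\item If $d\ge4$, then
\[
\tfrac18\,(L/y_0)^{(d-3)/2}\le p\le4\,(L/y_0)^{(d-3)/2},
\]
and the kinetic energy tends to infinity on almost every trajectory that does
not hit such a scatterer.
\end{enumerate}
\end{maintheorem}

Below, $C$ denotes constants that depend only on the table, unless stated
otherwise.

\subsection{Orbits and pseudo-orbits}

We allow each flight its own field. An \emph{$F$-flight} is a pair of points on
different scatterers joined by an $F$-trajectory that meets no scatterer
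interior. Tangencies are allowed. Ignoring obstacles, two points at distance
between $\tau_-/2$ and $\tau_++1$ are joined by one nearly straight
$F$-trajectory. Its initial and final directions are $C^2$ functions of the two
points, depending in a Lipschitz way on $F\in C^3$.

Take points $q_0,\dots,q_n\in\Gamma$ and fields $F_1,\dots,F_n$, and join
$q_{j-1}$ to $q_j$ using $F_j$. The \emph{defect} $\ep_j$, $0<j<n$, is the
distance between the direction leaving $q_j$ and the reflection of the direction
arriving there. A \emph{chain} is a sequence with zero defects. An \emph{orbit}
is a chain whose steps are flights. An \emph{$\eta$-pseudo-orbit} is a sequence
whose steps are within $\eta$ of zero-field flights and whose zero-field defects
are at most $\eta$. The next two lemmas are proved in Appendix~I.

\begin{lemma}\label{l.shadow}
There are $\eta>0$ and $\theta<1$ such that the following holds if
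$\varepsilon_0$ is small. Let $(q_j)_{j=0}^n$ be an $\eta$-pseudo-orbit, with
defects $\ep_j$ for given fields. For $p,q\in\Gamma$ within $\eta$ of $q_0,q_n$,
there is a chain $(q_j(p,q))$ from $p$ to $q$ with
\[
|q_j(p,q)-q_j|\le C\Big(\theta^j|p-q_0|+\theta^{n-j}|q-q_n|
+\sum_i\theta^{|i-j|}\ep_i\Big).
\]
No other chain from $p$ to $q$ is $\eta$-close to $(q_j)$. Moreover
$\|D_qq_j\|\le C\theta^{n-j}$ and $\|D^2_qq_j\|\le C$. Changing the fields by at
most $\ep$ in $C^3$ near the flights changes $q_j$ and $D_qq_j$ by at most $C\ep$.
\end{lemma}

\begin{lemma}\label{l.same}
There are $\eta'\in(0,\eta/2)$ and $k_0$ with the following property. Two
$\eta'$-pseudo-orbits of length $n$ on the same scatterers satisfy
$|q_j-\tilde q_j|\le\eta/2$ whenever both of these conditions hold:
\begin{itemize}
\item $j\ge k_0$ or $|q_0-\tilde q_0|\le\eta'$;
\item $j\le n-k_0$ or $|q_n-\tilde q_n|\le\eta'$.
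\end{itemize}
\end{lemma}

By compactness we can take $\varepsilon_0$ so small that every orbit is an
$\eta'$-pseudo-orbit. Then two orbits $(q_j)_{|j|\le k}$ and
$(\tilde q_j)_{|j|\le k}$ on the same scatterers, with fields within $\ep$,
satisfy
\begin{equation}\label{e.coding}
|q_j-\tilde q_j|\le C(\theta^{k-|j|}+\ep).
\end{equation}

The \emph{symbol} $\omega_j$ is the pair of scatterers visited at times $j-1$ and
$j$, modulo $\Z^d$. There are finitely many symbols. Let $\Delta_j$ be the vector
from the first of the two centres to the second, and
$S_n=\Delta_1+\dots+\Delta_n$.

\section{The transfer operator along fronts}

\textbf{Standing hypothesis of this section.} The fields are arbitrary and may
change at each flight. All constants are uniform in them.

\subsection{Fronts and tubes}

A \emph{past} $\alpha$ consists of a source $p\in\Gamma$ and of the scatterers
and fields of $n\ge1$ successive flights. Let $\Gamma_\alpha$ be the closed set
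of endpoints of the corresponding orbits. By lemmas~\ref{l.shadow}
and~\ref{l.same}, each $q_*\in\Gamma_\alpha$ ends exactly one such orbit, and the
orbits ending near $q_*$ belong to the family of chains $q_j(q)=q_j(p,q)$. Let
$\xi_\alpha(q)$ be the final direction of that chain. This \emph{front} is defined
on a ball of fixed radius about $q_*$, where its $C^2$ norm is at most $C$.

Suppose $\Gamma_\beta$ also contains a point close to $q_*$. Then, on a ball of
fixed radius,
\begin{equation}\label{e.fronts}
\|\xi_\alpha-\xi_\beta\|_{C^1}\le
\begin{cases}
C\theta^{k/2}&\text{in case (a)},\\
C\ep&\text{in case (b)}.
\end{cases}
\end{equation}
In case (a), the last $k$ flights of $\alpha$ and $\beta$ have the same
scatterers and fields. In case (b), the sources and all scatterers agree, and the
fields are within $\ep$ near the flights. In case (a), the two lemmas give the
$C^0$ bound $C\theta^k$, and we interpolate with the $C^2$ bound. Case (b) is the
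last assertion of lemma~\ref{l.shadow}.

Given the next field, let $\Phi(q,t)$ be the position at time $t$, ignoring
obstacles, of the ray leaving $q$ in the direction $R_q\xi_\alpha(q)$. Let $t$
range over $I=[\tau_-/2,\tau_++1+\max\operatorname{diam}\SO]$, where $\SO$ runs
over the scatterers. Appendix~I shows that, for a fixed small ball $U\subset\R^m$
of coordinates about $q_*$, the map $\Phi$ is a \emph{tube}. This means that
$\Phi\colon U\times I\to\R^d$ is an embedding, that $D\Phi$, $D^2\Phi$ and
$(D\Phi)^{-1}$ are bounded by $C$, and that its rays are $C^2$-close to
unit-speed lines. Rays from a point source, parametrized by their initial
direction, also form tubes.

For a compactly supported function $h$ of bounded variation on $\R^m$ and a
linear subspace $W$, put
\[
V_W(h)=\int\big|Dh|_W\big|,\qquad V(h)=V_{\R^m}(h).
\]
Consider a scatterer $\SO$, other than the starting one, that some ray of the
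tube meets by time $\tau_+$. Let $g$ be the $U$-component of $\Phi^{-1}$,
restricted to $\partial\SO$ and read in a chart. Put $J=|\det Dg|$ where the rays
enter $\SO$, and $J=0$ elsewhere. Then
\[
\SL h=(h\circ g)\,J
\]
is the density of the entry point. The following lemma is proved in Appendix~II.

\begin{lemma}\label{l.step}
There is a function $u$ on $U$ such that a ray enters the interior of $\SO$
exactly when $u>0$. Either $u\equiv\pm1$, or $\|u\|_{C^2}\le C$ and $|du|\ge1/C$.
Let $h$ be supported in a ball $U_\delta\Subset U$ of radius $\delta$, and put
$h^\pm=h1_{\{\pm u>0\}}$.
\begin{enumerate}
\item The entry points of the rays from $U_\delta$ form a set of diameter at most
$C\sqrt\delta$. At a grazing point, $du\circ Dg=0$.
\item If $G$ is the value of $Dg$ at one of these entry points, then
\[
V_W(\SL h)\le\|G\|\,V_{GW}(h)+C\sqrt\delta\,V(h).
\]
\item If $\zeta=du/|du|$ at some point of $U_\delta$, then
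\begin{gather*}
V_W(h^\pm)\le V_W(h)+C\delta V(h),\\
V(h^+)+V(h^-)\le V(h)+\frac{V_W(h)+C\delta V(h)}{\big|\zeta|_W\big|}.
\end{gather*}
\item For a second tube at $C^1$ distance $\ep$,
\[
\|h^\pm-\tilde h^\pm\|_1+\|\SL h-\tilde\SL h\|_1\le C\ep V(h).
\]
\end{enumerate}
\end{lemma}

One step of the dynamics on a tube is now explicit. The tube meets at most $K_0$
scatterers, in a definite order. At each of them we \emph{cut} the density into
$h^+$ and $h^-$, \emph{transport} $h^+$ by $\SL$, and pass $h^-$ to the next
scatterer. By (H2), nothing remains at the end.

\subsection{The Lasota--Yorke inequality}

A \emph{pair} consists of a past $\alpha$ and a density $\rho\ge0$ of bounded
variation on its last scatterer, vanishing outside $\Gamma_\alpha$. It represents
the image of $\rho\,dq$ under $q\mapsto(q,\xi_\alpha(q))$. Put
$\|\rho\|=\|\rho\|_1+\operatorname{Var}\rho$. Given the next $n$ fields, let
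$\rho_w$ be the density of the collision point after $n$ steps on the event that
the next symbols form the word $w$. It is carried by the past $\alpha w$.

A \emph{mixture} $\nu$ is a sum or integral of pairs. Its mass $|\nu|$ and its
norm $\|\nu\|$ are the corresponding integrals of $\|\rho\|_1$ and $\|\rho\|$.

Lemma~\ref{l.step}(2),(3) and a partition of unity give
$\sum_{|w|=1}\|\rho_w\|\le C\|\rho\|$. In the same way, a Lipschitz density of
directions at a point source becomes a mixture of bounded norm after one step.
Integrating over the source, we see that $\mu=T_0\mu$ is a mixture of finite norm.

\begin{proposition}\label{p.LY}
There is $n_0$ such that, for all pairs and all fields,
\begin{equation}\label{e.LY0}
\sum_{|w|=n_0}\|\rho_w\|\le\tfrac14\|\rho\|+C\|\rho\|_1 .
\end{equation}
Hence, after increasing $\theta<1$, we have for all $n$
\begin{equation}\label{e.LY}
\sum_{|w|=n}\|\rho_w\|\le C\theta^n\|\rho\|+C\|\rho\|_1 .
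\end{equation}
\end{proposition}

\begin{proof}
Fix $1<\Lambda<1/\theta$. For a past $\alpha$ of length $l$ and
$q\in\Gamma_\alpha$, define a norm on $T_q\Gamma$ by
\[
|z|_{\alpha,q}^2=\sum_{j=1}^l\Lambda^{2(l-j)}|Dq_j(q)z|^2 .
\]
By lemma~\ref{l.shadow}, these norms are uniformly equivalent to the Euclidean
norm and equicontinuous in $q$. If $\alpha'$ is $\alpha$ followed by one flight,
then $q_j'=q_j\circ g$, so
\begin{equation}\label{e.adapted}
|Dg\,z|_{\alpha,g(q')}\le\Lambda^{-1}|z|_{\alpha',q'} .
\end{equation}

Fix $n$. We claim that for every sequence of pairs whose supports have diameters
tending to zero, and every choice of fields,
\begin{equation}\label{e.local}
\limsup\ \frac1{\|\rho\|}\sum_{|w|=n}\|\rho_w\|\le C\Lambda^{-n}(K_0n+1)^m .
\end{equation}

By lemma~\ref{l.step}(1), the supports at all of the first $n$ steps have
diameters tending to zero. Read each density in a chart centred at a point of its
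support, with the Euclidean structure given by the norm just defined. On such
small supports, $V$ and $\|\cdot\|$ are uniformly comparable. Normalize by
$V(\rho)=1$. A cut is needed only when $u$ vanishes in the small ball carrying the
density.

Pass to a subsequence along which the finite tree of cuts and transports is
constant, and all conormals $\zeta$, matrices $G$ and variations $V(h)$ converge.
We keep the letters $\zeta,G$ for their limits, and write $\bar V(h)=\lim V(h)$.
By~\eqref{e.adapted}, $\|G\|\le\Lambda^{-1}$.

To each density $h$ in the tree we attach a subspace $W$ such that $V_W(h)\to0$.
We start with $W=\{0\}$. A cut keeps $W$ for both parts, and a transport replaces
$W$ by $G^{-1}W$. Lemma~\ref{l.step}(2),(3) shows that the property $V_W\to0$ is
preserved. A transport does not lower $\dim W$, and it multiplies $\bar V$ by at
most $\Lambda^{-1}$. There are two kinds of cut.
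\begin{itemize}
\item \emph{Good cut:} $\zeta|_W\ne0$. By lemma~\ref{l.step}(3),
$\bar V(h^+)+\bar V(h^-)\le\bar V(h)$.
\item \emph{Bad cut:} $\zeta|_W=0$. We know only that
$\bar V(h^\pm)\le\bar V(h)$. But in the transport of $h^+$ we have
$\zeta\circ G=0$, by lemma~\ref{l.step}(1). So $W$ and the image of $G$ both lie in
the hyperplane $\ker\zeta$, and
\[
\dim G^{-1}W=\dim\ker G+\dim(W\cap\operatorname{im}G)\ge\dim W+1 .
\]
\end{itemize}

Put $b(l,i)=\sum_{j\le i}\binom lj$. Suppose that $h$ has $t$ transports and at
most $l$ cuts ahead of it on each branch. Then its final descendants have total
$\bar V$ at most
\[
\Lambda^{-t}\,b(l,m-\dim W)\,\bar V(h).
\]
This follows by induction up the tree. At a bad cut we have $\dim W<m$, and we use
$b(l,i)=b(l-1,i)+b(l-1,i-1)$. Since $b(K_0n,m)\le(K_0n+1)^m$, this
proves~\eqref{e.local}.

Choose $n_0$ such that the right side of~\eqref{e.local} is less than $1/4$.
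There is then $\delta>0$ such that $\sum_{|w|=n_0}\|\rho_w\|\le\|\rho\|/4$ whenever
the support has diameter at most $\delta$. A Lipschitz partition of unity at that
scale adds at most $C\delta^{-1}\|\rho\|_1$ to the total norm. This
gives~\eqref{e.LY0}. Iteration and conservation of mass give~\eqref{e.LY}.
\end{proof}

\subsection{Dependence on the past and on the field}

\begin{lemma}\label{l.compare}
Let $(\alpha,\rho)$ and $(\beta,\rho)$ be pairs with the same density, and let
$\rho_w,\tilde\rho_w$ be their images.
\begin{enumerate}
\item[(a)] Suppose the last $k$ flights of $\alpha$ and $\beta$ have the same
scatterers and fields, and the future fields agree. Then
$\sum_{|w|=n}\|\rho_w-\tilde\rho_w\|_1\le C\theta^{k/2}\|\rho\|$ for all $n$.
\item[(b)] Suppose $\alpha=\beta$, and the future fields are within $\ep$ in
$C^3$ on the region reachable in $n$ steps. Then
$\sum_{|w|=n}\|\rho_w-\tilde\rho_w\|_1\le Cn\ep\|\rho\|$.
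\end{enumerate}
\end{lemma}

\begin{proof}
At step $j$, split $\rho_w$ and $\tilde\rho_w$ into their minimum and the two
remainders. The remainders have total mass $\|\rho_w-\tilde\rho_w\|_1$, which the
next step conserves. The minimum is carried by both pasts and has norm at most
$\|\rho_w\|+\|\tilde\rho_w\|$.

By~\eqref{e.fronts}, the two tubes are at $C^1$ distance at most
$C\theta^{(k+j)/2}$ in case (a), and $C\ep$ in case (b). Apply a partition of
unity and lemma~\ref{l.step}(4) to the minimum, and sum over $w$
using~\eqref{e.LY}. The $L^1$ difference grows in this step by at most $C\|\rho\|$
times that distance. Now sum over $j<n$.
\end{proof}

\section{Loss of memory}

\textbf{Standing hypothesis of this section.} The future field is a constant $E$,
and $T=T_E$. Pasts remain arbitrary and are taken modulo $\Z^d$.

\medskip
For mixtures $\nu,\nu'$ of equal mass, let $d_n(\nu,\nu')$ be the total variation
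norm of the difference of the laws of $(\omega_j)_{j>n}$. It is subadditive,
nonincreasing in $n$, and at most $2|\nu|$. Also
$d_n(\nu,\nu')=d_{n-k}(T^k\nu,T^k\nu')$ for $k\le n$.

\begin{theorem}\label{t.memory}
There are $\varepsilon_1,\kappa>0$ such that, for $|E|\le\varepsilon_1$,
\[
d_n(\nu,\nu')\le Ce^{-\kappa n}\max(\|\nu\|,\|\nu'\|).
\]
\end{theorem}

Let $a_n$ be the supremum of $d_n(\nu,\nu')$ over mixtures of norm at most one.
For $\kappa\ge0$ and an integer $n_*$, put
\[
A=1+\max_{n\le n_*}e^{\kappa n}a_n .
\]
Our aim is to bound $A$ independently of $n_*$.

Call two mixtures \emph{$k$-matched} if they are integrals, over the same
parameter space, of pairs as in lemma~\ref{l.compare}(a). Divide $\Gamma/\Z^d$
into cells that are uniformly bi-Lipschitz images of cubes of side $s$. Let
$\SZ(k,s)$ classify collisions by their cell and their last $k$ symbols.

\begin{lemma}\label{l.three}
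There are $\kappa_0>0$ and $\vartheta<1$ such that the following holds for
$0\le\kappa\le\kappa_0$, $n\le n_*$ and $\|\nu\|,\|\nu'\|\le B$.
\begin{enumerate}
\item $d_n(\nu,\nu')\le CAe^{-\kappa n}|\nu|^{3/4}B^{1/4}$.
\item If $\nu,\nu'$ are $k$-matched, then
$d_n(\nu,\nu')\le CAe^{-\kappa n}\vartheta^kB$.
\item Suppose all pasts end with $k$ flights in the field $E$, and
$\sum_{Z\in\SZ(k,s)}|\nu(Z)-\nu'(Z)|\le\ep$. Then
\[
d_n(\nu,\nu')\le CAe^{-\kappa n}
\Big(\vartheta^kB/s+(Bs+\ep)^{3/4}(B/s)^{1/4}\Big).
\]
\end{enumerate}
The constants do not depend on $E$, $\kappa$ or $n_*$.
\end{lemma}

\begin{proof}
(1) Take $e^{\kappa_0}\le\theta^{-1/4}$, and let $k\ge0$ be the least integer with
$\theta^kB\le|\nu|$. If $k\le n$, then~\eqref{e.LY} gives $d_n\le Ca_{n-k}|\nu|$.
If $k>n$, use $d_n\le2|\nu|$. In both cases
$d_n\le CAe^{-\kappa n}e^{\kappa k}|\nu|$, and
$e^{\kappa k}\le C(B/|\nu|)^{1/4}$.

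(2) Let $D(k,n)$ be the supremum of $d_n$ over $k$-matched mixtures of norm at
most one, and put $\vartheta=\theta^{3/8}$. By lemma~\ref{l.compare}(a),
$D(k,n)\le C\theta^{k/2}$.

After $l$ steps, the densities $\min(\rho_w,\tilde\rho_w)$ form $(k+l)$-matched
mixtures whose norm is at most a constant $C_1$ independent of $l$. The two
remainders have equal masses, at most $C\theta^{k/2}$, and norms at most $C$. So
by (1), for $n\ge l$,
\[
D(k,n)\le C_1D(k+l,n-l)+CAe^{-\kappa(n-l)}\vartheta^k .
\]
Fix $l$ with $C_1\vartheta^l\le1/4$, and decrease $\kappa_0$ so that
$e^{\kappa_0l}\le2$. The finite number
$D_*=\sup_{k,\,n\le n_*}e^{\kappa n}\vartheta^{-k}D(k,n)$ then satisfies
$D_*\le D_*/2+CA$.

(3) Restrict every density to every cell. By the trace inequality, the total norm
is now at most $CB/s$. By the Poincar\'e inequality, the total $L^1$ distance from
these restrictions to their cell averages is at most $CBs$.

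In the class $Z$, normalize the restrictions to probability densities, weighted
by their masses. Couple a mass $\min(\nu(Z),\nu'(Z))$ of the two families by the
product of the normalized weights. For each coupled pair of densities $h,h'$,
keep $\min(h,h')$. The kept parts are $k$-matched, with norm at most $CB/s$. The
remainders have equal masses, at most $CBs+\ep$, and norms at most $CB/s$. Apply
(2) to the kept parts and (1) to the remainders.
\end{proof}

The only qualitative input concerns the zero field. It is proved in Appendix~III.

\begin{proposition}\label{p.rigid}
Let $\chi$ be a function of the symbol with $|\chi|=1$. Every bounded measurable
solution of $\psi\circ T_0=\chi(\omega_1)\psi$ is almost everywhere constant on
the collisions with each scatterer. The graph of scatterers in $\R^d$, with an
edge for each zero-field flight without tangency, is connected. The map $T_0$ is
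weakly mixing.
\end{proposition}

\begin{lemma}\label{l.zero}
Given $B,k,s,\ep$, there is $N\ge k$ such that every mixture of mass one and norm
at most $B$ satisfies $\sum_{Z\in\SZ(k,s)}|T_0^N\nu(Z)-\mu(Z)|\le\ep$.
\end{lemma}

\begin{proof}
For $\kappa=0$ we have $A\le3$. So lemma~\ref{l.three}(3) and~\eqref{e.LY} give:
\begin{itemize}
\item[$(*)$] For all $B',\ep'>0$ there are $k',s',\ep''$ with this property. If
two mixtures of mass one and norm at most $B'$ have $T_0^{k'}$-images whose masses
on $\SZ(k',s')$ differ by at most $\ep''$ in total, then $d_{k'}\le\ep'$.
\end{itemize}

Call a probability \emph{asymptotic} if, for each word, the absolute difference
between its probability of occurring at time $n$ and its $\mu$-probability tends
to zero in Ces\`aro mean. By weak mixing, absolutely continuous probabilities are
asymptotic.

We show that a pair of mass one is asymptotic. It is the image of an $L^1$ density
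of directions at its source $p$ under the steps of its past. Up to a small error
in total variation, we may take that density Lipschitz and supported in the open
outward hemisphere. Average it over sources within distance $t$ of $p$, and apply
the same fields. This gives absolutely continuous mixtures with norm bounded
independently of $t$.

Almost every direction at $p$ gives an orbit with no tangency and no point on a
cell boundary. Hence, as $t\to0$, the masses on $\SZ(k',s')$ after $k'$ more steps
converge to those obtained from the source $p$. By $(*)$, the pair is asymptotic.
By dominated convergence, so is every mixture of mass one.

By $(*)$ again, the mixtures in the statement have a finite $\ep'$-net for some
$d_{k'}$. Fix $l$. There are arbitrarily large $N$ at which all members of the net
give the words $(\omega_{N-l},\dots,\omega_{N+l})$ nearly their
$\mu$-probabilities. The same then holds, up to $\ep'$, for all the mixtures.
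By~\eqref{e.coding}, these words determine $q_N$ modulo $\Z^d$ up to $C\theta^l$.
Since cell boundaries are $\mu$-null, it suffices to take $l$ large and $\ep'$
small.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t.memory}]
By~\eqref{e.LY}, all images of mixtures of norm at most one have norm at most a
constant $B$. Choose $s$, then $k$ and $\ep$, so that the bound in
lemma~\ref{l.three}(3) is at most $Ae^{-\kappa n}/4$.

There is $N\ge k$ such that
$\sum_Z|T_0^N\nu(Z)-T_0^N\nu'(Z)|\le\ep/2$ for all mixtures of equal mass and norm
at most one. This is trivial if the mass is at most $\ep/4$, and otherwise follows
from lemma~\ref{l.zero} after normalization. By lemma~\ref{l.compare}(b), the sum
is at most $\ep$ for $T_E$ if $|E|\le\varepsilon_1$ is small.

Finally choose $0<\kappa\le\kappa_0$ with $e^{\kappa N}\le2$. For $N\le n\le n_*$
we get $a_n\le Ae^{-\kappa(n-N)}/4$, so $e^{\kappa n}a_n\le A/2$. For $n<N$ we have
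$e^{\kappa n}a_n\le4$. Thus $A\le5$, for every $n_*$.
\end{proof}

\section{Proof of the theorems~\ref{t.A} and~\ref{t.B}}

\subsection{The steady state and Ohm's law}

Apply theorem~\ref{t.memory} to $\mu$ and $T_E\mu$. The laws of
$(\omega_{n+j})_{j\ge1}$ converge in total variation to a shift-invariant
probability $P_E$. Under any mixture $\nu$,
\begin{equation}\label{e.limit}
\big\|\operatorname{law}(\omega_{n+j})_{j\ge1}-|\nu|P_E\big\|
\le Ce^{-\kappa n}\|\nu\| .
\end{equation}
Apply this separately to the parts of $T_E^l\nu$ with prescribed
$\omega_1,\dots,\omega_l$, and sum using~\eqref{e.LY}. For functions $\phi,\phi'$
bounded by one, with $\phi$ depending on $\omega_1,\dots,\omega_l$ and $\phi'$ on
$(\omega_j)_{j>l+n}$, we get
\begin{equation}\label{e.decor}
\Big|\int\phi\phi'\,d\nu-\int\phi\,d\nu\int\phi'\,dP_E\Big|
\le Ce^{-\kappa n}\|\nu\| .
\end{equation}
In particular $P_E$ is mixing. Its generic sequences form a tail event, so
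by~\eqref{e.limit} they have full probability under $\mu$ too.

By~\eqref{e.coding}, a Lipschitz function $\varphi$ on $M$ is within
$C\theta^k\|\varphi\|_{\rm Lip}$ of a function $\varphi_k$ of
$\omega_{1-k},\dots,\omega_k$. Define
$\int\varphi\,d\mu_E=\lim_k\int\varphi_k\,dP_E$. Taking $k=\lfloor n/2\rfloor$
in~\eqref{e.limit} gives the exponential estimate in theorem~\ref{t.A}(1), after
decreasing $\kappa$. Genericity gives the statement on Birkhoff averages.

The same approximation applies to the length of a flight, whose averages
therefore converge to a number $\bar\tau_E$. Using~\eqref{e.coding},
\eqref{e.limit} and lemma~\ref{l.compare}(b), with $k$ and $n$ of order
$\log(1/|E|)$, we find $\bar\tau_E=\bar\tau+O(|E|\log(1/|E|))$. Thus $q(t)/t$
converges almost surely to
\begin{equation}\label{e.current}
\mathbf J(E)=\bar\tau_E^{-1}\int\Delta_1\,dP_E .
\end{equation}

At zero field, time reversal gives $\int\Delta_1\,d\mu=0$. By~\eqref{e.decor}, the
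series $\Sigma=\sum_{j\in\Z}\int\Delta_0\otimes\Delta_j\,d\mu$ converges
exponentially. For every mixture evolving at zero field,
\begin{equation}\label{e.variance}
\int\big(S_{n+1}^{\otimes2}-S_n^{\otimes2}\big)\,d\nu
=|\nu|\Sigma+O\big(e^{-\kappa n/3}\|\nu\|\big).
\end{equation}
Indeed, expand the left side into the terms $\Delta_j\otimes\Delta_{n+1}$ and their
transposes. Use~\eqref{e.decor} for $j<n/2$ and~\eqref{e.limit} for $j\ge n/2$. As
$q_n-q_0-S_n$ is bounded, $\mathbf D=\Sigma/\bar\tau$.

Suppose $\la\Sigma e,e\ra=0$. Then $\la e,S_n\ra$ is bounded in $L^2(\mu)$, so
$\la e,\Delta_1\ra=h\circ T_0-h$ for some real $h\in L^2(\mu)$.
Proposition~\ref{p.rigid}, applied to $\exp(ith)$ for rational $t$, shows that $h$
is constant on each scatterer. Then $h-\la e,\text{centre}\ra$ is constant on the
connected graph of scatterers in $\R^d$. Since $h$ is periodic, $e=0$. So $\Sigma$
is positive definite.

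It remains to compute the drift. The vector field $E-\la E,v\ra v$ on the unit
sphere has divergence $-m\la E,v\ra$. Hence the flow in $\R^d$ preserves
$e^{m\la E,q\ra}dq\,dv$, and its collision map preserves $e^{m\la E,q\ra}d\mu$.

Let $\tilde\mu$ be the probability on $M$ proportional to
$e^{m\la E,\,q-\text{centre}\ra}\mu$. It is a mixture of bounded norm. The density
of $T_E^n\tilde\mu$ with respect to $\tilde\mu$ is
$\exp(m\la E,\Delta_{1-n}+\dots+\Delta_0\ra)$. Time reversal preserves
$\tilde\mu$, conjugates $T_E$ to its inverse, and turns this sum into $-S_n$.
Therefore
\[
\int S_n\,d\tilde\mu=-\int S_ne^{-m\la E,S_n\ra}\,d\tilde\mu .
\]
When $n|E|\le1$, this gives
\[
\int S_n\,d\tilde\mu=\frac m2\int S_n\la S_n,E\ra\,d\tilde\mu+O(n^3|E|^2).
\]
By lemma~\ref{l.compare}(b), we may evaluate the integral on the right at zero
field, with a further error $O(n^3|E|^2)$. Subtract the identities for $n+1$ and
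$n$, with $n$ a large multiple of $\log(1/|E|)$. By~\eqref{e.limit}
and~\eqref{e.variance},
\begin{equation}\label{e.ohm}
\int\Delta_1\,dP_E=\frac m2\,\Sigma E+O\big(|E|^2\log^3(1/|E|)\big).
\end{equation}
Together with~\eqref{e.current}, this proves theorem~\ref{t.A}.

\subsection{The Galton board}

Choose a field $F$ equal to $\gamma/(2y)$ for all large $y$, and take $L$ much
larger than that threshold. Let $Y_n$ be the depth of the $n$-th scatterer visited
under $F$, and let $t_*$ be the first $n$ with $Y_n\le L$. Until time $t_*$ this is
the Galton board. The increments of $Y_n$ are bounded. Put
\[
\SA f=\frac{\la\Sigma\gamma,\gamma\ra}2\Big(f''+\frac m{2y}f'\Big).
\]

\begin{lemma}\label{l.dynkin}
Let $a\in\R$, and let $f$ satisfy $|f^{(j)}(y)|\le C_fy^{-a-j}$ for $y\ge1$ and
$0\le j\le3$. For large $L$, every $N$, and $t=\min(N,t_*)$,
\[
\Big|\Ex f(Y_t)-f(y_0)-\Ex\sum_{n<t}\SA f(Y_n)\Big|
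\le C\,\Ex\Big[y_0^{-a-1/2}+Y_t^{-a-1/2}+\sum_{n<t}Y_n^{-a-5/2}\Big].
\]
Here $C$ may depend on $a$ and $C_f$, but not on $L$, $N$ or $y_0$.
\end{lemma}

\begin{proof}
Using a smooth dyadic partition of unity, write $f=\sum_if_i$ on $y\ge L/2$. Each
$f_i$ is supported in $[2^{i-1},2^{i+1}]$ and obeys the same bounds as $f$, up to a
constant. Put $k_i=K_1i$, with $K_1$ a large fixed integer.

Consider a pair $\nu$ with density $\rho$, on a scatterer of depth $y\ge L$, and
restart time there. We claim that, for $k=k_i$,
\begin{equation}\label{e.onestep}
\int\big(f_i(Y_{k+1})-f_i(Y_k)\big)\,d\nu
=|\nu|\,\SA f_i(y)+O\big(y^{-a-5/2}\|\rho\|\big).
\end{equation}
Both the left side and $\SA f_i(y)$ vanish unless $2^{i-2}\le y\le2^{i+2}$, so
assume this. With $X_j=Y_j-y=\la\gamma,S_j\ra$, the integrand equals
\[
f_i'(y)\la\gamma,\Delta_{k+1}\ra+\tfrac12f_i''(y)(X_{k+1}^2-X_k^2)
+O(k^3y^{-a-3}).
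\]
In the region reachable in $k+1$ steps, $F$ is within $Ck/y^2$ of the constant
$E=\gamma/(2y)$, and within $C/y$ of zero. By lemma~\ref{l.compare}(b), we may
evaluate the first term in the field $E$ and the second at zero field. The total
error is $O(k^3y^{-a-3}\|\rho\|)$. Now~\eqref{e.limit}, \eqref{e.ohm}
and~\eqref{e.variance} give~\eqref{e.onestep} if $K_1$ is large.

For each $i$ we have the telescoping identity
\[
f_i(Y_{t+k_i})-f_i(Y_{k_i})
=\sum_{n<t}\big(f_i(Y_{n+k_i+1})-f_i(Y_{n+k_i})\big).
\]
The event $n<t_*$ depends on the first $n$ symbols, so at time $n$ it is carried by
a subfamily of the pairs. Apply~\eqref{e.onestep} to that subfamily and sum over
$i$. Each depth involves boundedly many $i$.

Removing the delays $k_i$ on the left side costs
$O(y_0^{-a-1}\log y_0+Y_t^{-a-1}\log Y_t)$. The remaining error is at most
$C\sum_{n<N}H_n$, where $H_n$ is the total of $Y_n^{-a-5/2}\|\rho_w\|$ over that
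subfamily. For large $L$, the weight changes by a factor at most two in $n_0$
steps. So~\eqref{e.LY0} gives
\[
H_{n+n_0}\le\tfrac12H_n+C\,\Ex\big[Y_n^{-a-5/2}1_{\{n<t_*\}}\big].
\]
Also $H_n\le Cy_0^{-a-5/2}$ for $n<n_0$. Summing over $n$ proves the lemma.
\end{proof}

Note that $\SA y^b$ is a positive multiple of $b(b-1+m/2)y^{b-2}$, and $\SA\log y$
is a positive multiple of $(m/2-1)y^{-2}$. Below, $c_1$ denotes positive constants.

\emph{The case $d\le3$.} Take $f=\log y-y^{-1/4}$ and $a=-1/8$. Since $m\le2$, we
have $\SA f\le-c_1y^{-9/4}$. For large $L$ this dominates the error $Cy^{-19/8}$.
Lemma~\ref{l.dynkin} gives, uniformly in $N$,
\[
\Ex\log Y_t+c_1\,\Ex\sum_{n<t}Y_n^{-9/4}\le\log y_0+C .
\]
The bound on the sum implies that $Y_n\to\infty$ almost surely on
$\{t_*=\infty\}$. The bound on $\Ex\log Y_t$ and Fatou's lemma then force that event
to be null.

\emph{The case $d\ge4$.} Take $a=(d-3)/2>0$ and $f_\pm=y^{-a}\pm y^{-a-1/4}$. Then
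$\SA f_\pm=\pm c_1y^{-a-9/4}$, which again dominates the error for large $L$.
Applying lemma~\ref{l.dynkin} to $f_-$ and to $f_+$ gives
\[
\tfrac12\,\Ex Y_t^{-a}+c_1\,\Ex\sum_{n<t}Y_n^{-a-9/4}\le2y_0^{-a},
\qquad
2\,\Ex Y_t^{-a}\ge\tfrac34\,y_0^{-a}.
\]
The first inequality shows that $Y_n\to\infty$ almost surely on $\{t_*=\infty\}$.
Hence $\Ex Y_t^{-a}\to\Ex[Y_{t_*}^{-a}1_{\{t_*<\infty\}}]$ as $N\to\infty$. Since
$L^{-a}\le Y_{t_*}^{-a}\le2L^{-a}$, the two inequalities give the bounds on $p$.
This proves theorem~\ref{t.B}.

\section{Final comments}

\begin{itemize}
\item In dimension three the operator $\SA$ is exactly critical, so the leading
term of Ohm's law alone would not decide recurrence. The proof needs the power
saving in~\eqref{e.ohm} and the linear dependence on the field in
lemma~\ref{l.compare}(b).
\item Disjointness of the scatterers is used in an essential way. At a corner,
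neither branch of a cut has a degenerate derivative, so a bad cut need not
enlarge the subspace $W$.
\item We have not proved the limit law for the speed that~\cite{CD} obtains in the
plane, nor treated infinite horizon.
\end{itemize}

\section{Appendix I: pseudo-orbits}

There are $N_0$ and $c_0>0$ such that, for small $\eta$, any $N_0$ consecutive
interior points of an $\eta$-pseudo-orbit include one with $c_j\ge c_0$.
Otherwise a limit of such sequences would contain a straight segment longer than
$\tau_+$ that meets no interior. We call these collisions \emph{deep}.

\begin{proof}[Proof of lemma~\ref{l.shadow}]
First take a zero-field orbit. Let $e_j,\tau_j$ be the direction and length of the
segment from $q_j$ to $q_{j+1}$, and $\pi_j$ the projection onto $e_j^\perp$. For
variations $z_j\in T_{q_j}\Gamma$, put
\[
b_j=\pi_j(z_{j+1}-z_j)/\tau_j,\qquad r_j=|\pi_jz_j|=|\pi_{j-1}z_j| .
\]
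The linearized reflection law, with forcing $f_j\in e_j^\perp$, reads
\begin{equation}\label{e.lin}
b_j=R_{q_j}b_{j-1}+2c_jKz_j-2\la e_{j-1},Kz_j\ra\nor+f_j .
\end{equation}
Taking the scalar product with $z_j$ gives
\begin{equation}\label{e.energy}
\la z_j,b_j\ra-\la z_{j-1},b_{j-1}\ra
=\tau_{j-1}|b_{j-1}|^2+2c_j\la Kz_j,z_j\ra+\la f_j,z_j\ra .
\end{equation}
The normal component of~\eqref{e.lin} bounds $2|\la e_{j-1},Kz_j\ra|$ by
$|b_{j-1}|+|b_j|+|f_j|$. Split one factor of $\la z_j,Kz_j\ra$ along $e_{j-1}$ and
its orthogonal complement. Since $K>0$, this yields
\begin{equation}\label{e.coerc}
|z_j|\le C(r_j+|b_{j-1}|+|b_j|+|f_j|).
\end{equation}

Suppose $z_0=z_n=0$, and let
$\mathcal E=\sum\tau_j|b_j|^2+2\sum c_j\la Kz_j,z_j\ra$. Summing~\eqref{e.energy}
gives $\mathcal E=-\sum\la f_j,z_j\ra$. We have $|r_{j+1}-r_j|\le\tau_j|b_j|$, and
each index is within $N_0$ of an endpoint or of a deep collision. Hence
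$\sum r_j^2\le C\mathcal E$. By~\eqref{e.coerc},
\[
\|z\|_{\ell^2}^2\le C\|f\|_{\ell^2}\|z\|_{\ell^2}+C\|f\|_{\ell^2}^2 .
\]

For an $\eta$-pseudo-orbit with fields, the same relations hold with relative
errors $O(\eta+\varepsilon_0)$ in the neighbouring $z_j$, and $c_j\ge-C\eta$. These
errors are absorbed by the left side. So the square block-tridiagonal operator
$z\mapsto f$ has a uniformly bounded inverse on $\ell^2$.

Conjugating by the weights $e^{s|j-i|}$ changes the operator by $O(s)$. Taking $s$
small shows that the blocks of its inverse are $O(\theta^{|i-j|})$; this is the
Combes--Thomas argument. The bound is stable under small changes of the blocks.

The reflection equations, written in charts and projected by $\pi_j$, are
uniformly $C^2$ on $\ell^\infty$. The implicit function theorem gives existence,
uniqueness, the $C^2$ bound and the dependence on the fields. The exponential
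estimates follow by applying the inverse to the differentiated equations and to
their mean value form.
\end{proof}

\begin{proof}[Proof of the tube property]
Let $z_j=Dq_j(q_*)z$. Then $z_0=0$, $z_n=z$ and $\sum|z_j|^2\le C|z|^2$. Let $b_n$
be the variation of the outgoing direction. Sum~\eqref{e.energy} up to $j=n$, and
estimate $r_n$ by looking back to a deep collision or to the source.
With~\eqref{e.coerc}, we obtain for $t\in I$
\[
\la z+tb_n,b_n\ra\ge|z|^2/C .
\]
Since $b_n\perp e_n$ and $|b_n|\le C|z|$, the component of $z+tb_n$ orthogonal to
$e_n$ has length at least $|z|/C$. The next field changes $D\Phi$ by
$O(\varepsilon_0)$. So $D\Phi$ is uniformly invertible along the central ray. The
$C^2$ bound makes $\Phi$ an embedding on a tube of fixed radius. For a point source
the assertion is immediate.
\end{proof}

\begin{proof}[Proof of lemma~\ref{l.same}]
If the lemma fails, a limit gives two distinct zero-field orbits on the same
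scatterers, indexed by an interval of $\Z$, which agree at each finite end. Put
\[
Q_j^-=\la q_j-\tilde q_j,e_{j-1}-\tilde e_{j-1}\ra,\qquad
Q_j^+=\la q_j-\tilde q_j,e_j-\tilde e_j\ra .
\]
Direct computation and strict convexity give
\begin{align*}
Q_{j+1}^--Q_j^+&=\tfrac12(\tau_j+\tilde\tau_j)|e_j-\tilde e_j|^2,\\
Q_j^+-Q_j^-&=2\la q_j-\tilde q_j,\,c_j\nor(q_j)-\tilde c_j\nor(\tilde q_j)\ra
\ge(c_j+\tilde c_j)|q_j-\tilde q_j|^2/C .
\end{align*}
So $Q$ is bounded and nondecreasing, and it vanishes at finite ends. Toward an
infinite end its increments tend to zero. Thus the two orbits approach each other
at the deep collisions, and $Q\to0$ there as well.

Hence $Q\equiv0$. All directions agree, and the orbits share a point, either an end
or a deep collision. A line has only one entry point and one exit point on a
strictly convex body. So the orbits coincide, which is a contradiction.
\end{proof}

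\section{Appendix II: cutting and transporting densities}

We prove lemma~\ref{l.step}. The standard facts about functions of bounded
variation are in~\cite[Chapter~3]{AFP}. By mollification and lower semicontinuity,
we may assume that $h$ is smooth.

Let $\varrho$ be the signed distance to $\partial\SO$, negative inside. Near
$\partial\SO$, its second derivative along a ray is at least $1/C$ wherever its
first derivative is small. If $U$ is small enough, one of three cases occurs: all
rays miss $\SO$; all enter with $c\ge1/C$; or all pass near tangency. In the first
two cases put $u\equiv-1$ and $u\equiv1$, respectively. In the third put
\[
u(x)=-\min_t\varrho(\Phi(x,t)).
\]
The minimum is nondegenerate, so $u$ is $C^2$. There $\nabla\varrho$ is orthogonal
to the ray and $du=-\la\nabla\varrho,\partial_x\Phi\ra$, so $|du|\ge1/C$.

The lower bound on the second derivative shows that the entry point is
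$1/2$-H\"older in $x$, and that $c\ge\sqrt u/C$. Also $u\circ g\ge0$, with equality
at grazing points, so $du\circ Dg=0$ there. This proves (1).

Integrating along lines transverse to the level sets of $u$, we get
\begin{equation}\label{e.layer}
\int_{\{u\in I'\}}|h|\le C|I'|\,V(h)
\end{equation}
for every interval $I'$. On $U_\delta$ the function $u$ varies by at most
$C\delta$. Therefore
\begin{equation}\label{e.sqrt}
\int_{\{u>0\}}|h|/c\le C\sqrt\delta\,V(h).
\end{equation}
When $u\equiv1$, the same bound follows from $\|h\|_1\le C\delta V(h)$.

Up to the area factor of the chart,
$J=\max(0,-\la\partial_t\Phi,\nor\ra)/|\det D\Phi|$. Thus $J$ is Lipschitz and
comparable to $c$ at entry points. In particular $\SL h$ has no jump at the grazing
set, and
\[
D(\SL h)=J\,(Dh\circ g)Dg+(h\circ g)\,DJ .
\]
Change variables by $g$. In the first term, $\|Dg-G\|\le C\sqrt\delta$. The second
term is bounded using~\eqref{e.sqrt}. This proves (2).

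For (3), straighten $\{u=0\}$ by a diffeomorphism whose derivative is within
$C\delta$ of the identity on $U_\delta$. This changes each $V_W$ by at most
$C\delta V(h)$. So suppose $\{u=0\}$ is a hyperplane with unit conormal $\zeta$, and
let $t_h$ be the integral of $|h|$ over it. Integrate along the direction of $W$ on
which $\zeta$ is largest. On either side of the hyperplane we get
\[
\big|\zeta|_W\big|\,t_h\le\int_{\{\mp u>0\}}\big|Dh|_W\big| .
\]
The left side is exactly the contribution of the new jump to $V_W(h^\pm)$. Hence
$V_W(h^\pm)\le V_W(h)$. Also
$V(h^+)+V(h^-)=V(h)+2t_h\le V(h)+V_W(h)/\big|\zeta|_W\big|$.

For (4), we may assume $\ep$ small and use the same case for both tubes. Then
$|u-\tilde u|\le C\ep$, and~\eqref{e.layer} bounds $\|h^\pm-\tilde h^\pm\|_1$. The
maps $\Phi_s=(1-s)\Phi+s\tilde\Phi$ are tubes, and
$|\partial_sg_s|+|\partial_sJ_s|\le C\ep$. By~\eqref{e.sqrt},
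\[
\|\partial_s\SL_sh\|_1\le C\ep\Big(V(h)+\int_{\{u_s>0\}}|h|/c_s\Big)\le C\ep V(h).
\]
Integrating in $s$ completes the proof.

\section{Appendix III: eigenfunctions at zero field}

We prove proposition~\ref{p.rigid}. Write $T=T_0$, and let $|\psi|\le1$ satisfy
$\psi\circ T=\chi(\omega_1)\psi$.

\medskip
\emph{Step 1: $\psi$ has locally bounded variation in the interior of $M$.}
Let $\mathrm{cl}(x)$ be the minimum of $c(x)$, $c(Tx)$, and the distance from the
flight $[q_0,q_1]$ to the other scatterers. The lines that miss a convex body by
less than $\ep$ have measure $O(\ep)$, so $\mu(\mathrm{cl}\le\ep)\le C\ep$. For a
large constant $C_2$, put
\[
M_\delta=\{x:\ \mathrm{cl}(T^jx)\ge C_2\delta\theta^{|j|/2}
\text{ for all }j\in\Z\}.
\]
By invariance, $\mu(M\setminus M_\delta)\le C\delta$. Let $\mathcal R$ be the set of
$(x,y)\in M_\delta^2$ at distance at most $\delta$.

For $(x,y)\in\mathcal R$, the sequence
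$q_{-n}(x),\dots,q_{-1}(x),q_0(y),\dots,q_n(y)$ is a pseudo-orbit with two defects,
of size $O(\delta)$. Lemma~\ref{l.shadow} gives a chain with the same ends. It is
within $C\delta\theta^{|j|}$ of $x$ at times $j\le0$, and of $y$ at times $j\ge0$.
By the choice of $C_2$ it is an orbit without tangencies. Let $z$ be its point in
$M$ at time zero, and define $z'$ by exchanging $x$ and $y$.

On the set of orbits with prescribed scatterers, use $(q_{-n},q_n)$ as
coordinates. Applying the inverse branches successively, we see that $\mu$ has
density
\[
\mathcal J=\mathrm{const}\cdot c_{-n}\prod_{j=1-n}^n\frac{c_j}{|\det D\Phi_j|} .
\]
Here $\Phi_j$ is the tube of the $j$-th flight for the source $q_{-n}$, evaluated at
$q_j$.

For $j\le0$, the orbits $z$ and $x$ use the same tube at nearby points. For $j>0$,
the tubes of $z$ and $y$ are $C\theta^{j/2}$-close in $C^1$, by~\eqref{e.fronts}.
The definition of $M_\delta$ controls the ratios of the $c_j$. So the logarithms of
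the ratios of corresponding factors are $O(\theta^{|j|/2})$, and
\[
\mathcal J(x)\mathcal J(y)\le C\mathcal J(z)\mathcal J(z').
\]
The map $(x,y)\mapsto(z,z')$ is injective, and locally it only exchanges
coordinates. Hence $\iint_{\mathcal R}h(z)\,d\mu\,d\mu\le C\int h\,d\mu$ for every
$h\ge0$, uniformly in $n$.

The orbits $y$ and $z$ share $\omega_1,\dots,\omega_n$, so
$|\psi(y)-\psi(z)|=|\psi(T^ny)-\psi(T^nz)|$ almost everywhere. The last two points
are $C\theta^n$-close. Thus, for any continuous $\psi'$,
\[
\limsup_{n\to\infty}\iint_{\mathcal R}|\psi(y)-\psi(z)|\,d\mu\,d\mu
\le C\|\psi-\psi'\|_{L^1(\mu)} .
\]
The same holds for $x$ and $z$, using negative times. We conclude that
$\psi(x)=\psi(y)$ almost everywhere on $\mathcal R$. Since $\dim M=2m$,
\[
\iint_{\operatorname{dist}(x,y)\le\delta}|\psi(x)-\psi(y)|\,d\mu\,d\mu
\le C\delta^{2m+1}.
\]
So the mollifications of $\psi$ at scale $\delta$ have gradients locally bounded in
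$L^1$, which proves step~1.

\medskip
\emph{Step 2: $D\psi=0$.}
A tangent vector $X$ to $M$ determines a Jacobi field. We denote by $a_X(t)$ the
displacement orthogonal to the trajectory and by $b_X(t)$ the variation of
velocity. The invariant symplectic form is
$\Omega(X,Y)=\la a_X,b_Y\ra-\la a_Y,b_X\ra$. As in~\eqref{e.energy}, the quantity
$\la a_X,b_X\ra=\frac12\frac d{dt}|a_X|^2$ grows at rate $|b_X|^2$ in flight, and by
$2c\la K\delta q,\delta q\ra$ at a collision. In particular $|a_X|^2$ is convex in
time.

Taking $\mu$ as the reference volume, write $D\psi=\Omega(X,\cdot)\,\mathfrak m$,
with $\mathfrak m\ge0$ and $X$ a complex vector field of unit length. The set
$M_1=\{c\ge c_0\}$ has finite $\mathfrak m$-measure. Let $O_n$ be the open set of
interior points whose next $n$ flights have no tangency. There $T^n$ is a
symplectic diffeomorphism onto its image, and $\psi\circ T^n$ is a locally constant
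unimodular multiple of $\psi$. Therefore
\[
\int_{O_n\cap T^{-n}M_1}|DT^nX|\,d\mathfrak m\le\mathfrak m(M_1).
\]
Every orbit visits $M_1$ at least once in $N_0$ steps. By Fatou's lemma,
$\liminf_{t\to\infty}|a_X(t)|<\infty$ at $\mathfrak m$-almost every point with no
future tangency.

The points with a future tangency lie on countably many $C^1$ hypersurfaces. If the
first tangency occurs at time $t^+$, with normal $\nor'$, the conormal of the
hypersurface is $Y\mapsto\la\nor',a_Y(t^+)\ra$. The restriction of $D\psi$ to a $C^1$
hypersurface is conormal to it~\cite[Theorem~3.77]{AFP}. Hence $a_X(t^+)=0$ at
$\mathfrak m$-almost every such point.

The same conclusions hold in the past. So, for $\mathfrak m$-almost every point,
consider the maximal time interval about zero without tangencies. The nonnegative
convex function $|a_X|^2$ vanishes at each finite end of this interval, and has
finite lower limit at each infinite end. It is therefore constant. Then $b_X=0$ on
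the flights next to time zero, and $c\la K\delta q,\delta q\ra=0$ at that
collision. This gives $X=0$, which is impossible. So $\mathfrak m=0$.

The collisions with one scatterer form a set with connected interior. Hence $\psi$
is constant on each such set.

\medskip
\emph{Step 3: the graph of scatterers.}
Divide the scatterers into two nonempty classes. The distances between scatterers
form a discrete set, so some pair from different classes is closest. The shortest
segment between them meets both orthogonally, and it meets no other scatterer. It
is thus an edge, and the graph is connected.

The graph also contains a triangle. The hypersurfaces of lines tangent to two
different scatterers meet transversally, since their conormals correspond to
affine Jacobi fields vanishing at different points. So there is a line tangent to a
scatterer $\SO$ and to no other one nearby, which enters a scatterer on each side of
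the tangency. Nearby lines join these two scatterers to each other and to $\SO$.

Finally, let $\psi\ne0$ be a bounded eigenfunction with eigenvalue $\lambda$. Its
constant value is multiplied by $\lambda$ along each edge. By connectedness it never
vanishes, and the triangle gives $\lambda=\lambda^2$. Thus $\lambda=1$ and $\psi$ is
constant. So $T$ is weakly mixing.

\end{document}
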